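\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\Rset}{\mathbb R}
\newcommand{\Cset}{\mathbb C}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}
\title{Noncommutative Brownian motions of dimension less than two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46L53; Secondary 46L37, 60G09, 17B37}
\keywords{Spreadability, noncommutative Brownian motion, hyperfinite factor, Kauffman bracket, quantum Serre relations}

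\begin{abstract}
A classical continuous process with spreadable increments is a mixture of Brownian motions. We determine the ergodic tracial noncommutative Brownian motions with spreadable increments whose dimension, a Murray--von Neumann version of the number of driving noises, is less than $2$. The dimension is then $2\cos(\pi/n)$, the moments are averages of Kauffman brackets, and every $n\ge3$ occurs.

Dimension $1$ is Bose or Fermi statistics. The other processes are not exchangeable, and they generate the hyperfinite $\mathrm{II}_1$ factor whenever their tail algebra is injective. In particular, this factor carries a selfadjoint Brownian motion with trivial tail whose dimension is the golden ratio. Hyperfiniteness comes from the quantum Serre relations of affine type $A_2^{(2)}$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction and main result}

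In continuous time, the extended de Finetti theorem says that a process with spreadable increments is a mixture of L\'evy processes \cite[Theorem 1.15]{Kal}. If the paths are continuous, it is a mixture of Brownian motions with drift. After conditioning on the tail and making an affine change of coordinates, one integer is left: the dimension.

K\"ostler \cite{Ko} proved that noncommutative spreadability still implies conditional independence over the tail algebra. But independence no longer determines mixed moments, and spreadability no longer implies exchangeability \cite{GK}. K\"ostler and Speicher \cite{KS} showed that the moments of a continuous flow with spreadable increments are sums over ordered pair partitions, with weights that remain to be found. The identification of concrete laws is singled out as a problem in \cite[Section 9.2]{Ko}, with particular attention to the hyperfinite $\mathrm{II}_1$ factor $\cR$. The standard examples in injective algebras are built from Bose and Fermi noise. The $q$-Brownian motions \cite{BKS}, which interpolate between these two, generate non-injective algebras \cite{Nou}.

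We show that the classical dimension has a noncommutative counterpart, that it obeys Jones' restriction \cite{Jo}, and that below the critical value $2$ there is a complete answer.

Let $\cM$ be a von Neumann algebra with a faithful normal tracial state $\tau$, and put $L^{\infty-}=\bigcap_{p<\infty}L^p(\cM)$. Intervals are bounded and of the form $(u,v]$. We write $I<J$ if $I$ lies to the left of $J$.

\begin{Definition}\label{def:flow}
A \emph{Brownian flow} is a nonzero finite family $B=(B^a)_a$ of maps $I\mapsto B^a_I$ into the selfadjoint part of $L^{\infty-}$, whose spectral projections generate $\cM$, such that:
\begin{enumerate}
\item[(i)] $B^a_{(u,v]}+B^a_{(v,w]}=B^a_{(u,w]}$;
\item[(ii)] for $I_1<\dots<I_k$, the mixed moments of $(B_{I_1},\dots,B_{I_k})$ depend only on the lengths $|I_1|,\dots,|I_k|$;
\item[(iii)] $\|B^a_I\|_p\le C\sqrt{p|I|}$ for some $C$, all $I$ and all $p\ge2$.
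\end{enumerate}
The flow is \emph{exchangeable} if (ii) holds for disjoint intervals in any order.
\end{Definition}

Condition (ii) is spreadability of the increments, and (iii) excludes drift and jumps. Let $\cM_S$ be generated by the increments over intervals contained in $S\subset\Rset$, and let $\cN=\bigcap_n\cM_{(n,\infty)}$ be the \emph{tail algebra}. The flow is \emph{ergodic} if $\cN\cap Z(\cM)=\Cset$. This holds, for example, if $\cN$ or $\cM$ is a factor. Throughout we put
\[
G=(0,1],\qquad \cQ=\cM_{\Rset\setminus G},\qquad
X=\overline{\operatorname{span}}\,\{yB^a_Gz: y,z\in\cQ,\ a\}\subset L^2(\cM).
\]
Thus $X$ is the bimodule that one increment generates over its past and future. The \emph{dimension} $d$ of the flow is the Murray--von Neumann dimension of $X$ as a right $\cQ$-module. Brownian motion in $\Rset^s$ has $d=s$, Clifford Brownian motion has $d=1$, and free Brownian motion has $d=\infty$.

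\begin{Theorem}\label{thm:main}
Let $B$ be an ergodic Brownian flow of dimension $d<2$.
\begin{enumerate}
\item[(a)] $d=2\cos(\pi/n)$ for an integer $n\ge3$.
\item[(b)] There is $A\in\Cset$ with $|A|=1$ and $d=-A^2-A^{-2}$ such that the moments of $B$, conditioned on $\cQ$, are given by the Kauffman bracket with parameter $A$, as in \eqref{eq:wick}. The flow is exchangeable if and only if $d=1$.
\item[(c)] $\cM$ is injective if and only if $\cN$ is injective. If $d>1$, then $\cM$ is a $\mathrm{II}_1$ factor.
\end{enumerate}
Conversely:
\begin{enumerate}
\item[(d)] Every such pair $(n,A)$ comes from an ergodic flow with $\cN=\Cset^{n-1}$. For $n\ge4$ this flow generates $\cR$.
\end{enumerate}
\end{Theorem}

For a single process with trivial tail the answer can be written without bimodules. Let $\pi$ be a pair partition of $\{1,\dots,m\}$, and let $t$ assign distinct times to its blocks. Draw $\pi$ as a system of chords in a disc. At every crossing, let the chord with the later time pass over. Kauffman's rule \cite{Kau} replaces each crossing by its two smoothings, with coefficients $A$ and $A^{-1}$, and each closed loop by the factor $d$. The result is a linear combination $\langle\pi,t\rangle$ of noncrossing pairings. Let $[\pi,t]$ be the sum of its coefficients. Given intervals $I_1,\dots,I_m$, put $I(\pi)=\prod_{\{i,j\}\in\pi}(I_i\cap I_j)$.

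\begin{Theorem}\label{thm:scalar}
The Brownian flows with one component, $\cN=\Cset$, $\tau(B_G^2)=1$ and $d<2$ are exactly those with moments
\begin{equation}\label{eq:scalar}
\tau(B_{I_1}\cdots B_{I_m})=\sum_{\pi}\int_{I(\pi)}[\pi,t]\,dt,
\end{equation}
where $-A^2-A^{-2}=2\cos(\pi/n)$ and $n\ge3$ is \emph{odd}. Every such $A$ occurs, the dimension is $2\cos(\pi/n)$, and
\[
\tau(B_G^4)=2+A+A^{-1}=2\pm2\sin(\pi/2n).
\]
For $n=3$ these are the classical and the Clifford Brownian motion. For $n\ge5$ they are not exchangeable and generate $\cR$.
\end{Theorem}

The case $n=5$ is the Brownian motion of dimension $(1+\sqrt5)/2$.

The main difficulty is injectivity. These flows look like $q$-Brownian motions with a nonscalar crossing weight, so one might expect them to be non-injective. Increments over disjoint intervals turn out to satisfy a braid relation, but this relation does not directly restrict the components of one increment. We show that these components satisfy further relations, the first of which has degree five for generic $A$. They are the Serre relations of an affine quantum group, and they reduce the growth of the polynomial algebra to $e^{O(\sqrt k)}$. This is borderline for a F{\o}lner argument, because the increments need not be bounded. The borderline case is settled by showing that braid statistics excludes Bose condensation.

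Several ingredients have precedents. Fock spaces deformed by a Yang--Baxter operator go back to Bo\.zejko and Speicher \cite{BS}. For the role of crossing symmetry see \cite{CL}, and for bimodule versions see \cite{KW}. Scalar anyon fields are studied in \cite{LM,BLW}, and L\'evy processes on braided spaces in \cite{Fr}. The graph model of Section \ref{sec:existence} is a braided counterpart of the free model of Guionnet, Jones and Shlyakhtenko \cite{GJS}. That slow growth gives amenability is an idea of Kirchberg and Vaillant \cite{KV}; see also \cite{CS}. We bound braided symmetrizers by Rosso's method \cite{Ro} of placing them inside a larger quantum group. The same quantum group occurs in Smirnov's work on integrable perturbations of minimal models \cite{Sm}. To our knowledge, the classification and the injectivity theorem are new.

The paper is organized as follows. Section \ref{sec:prelim} derives the required independence from the noncommutative extended de Finetti theorem. Sections \ref{sec:braid} and \ref{sec:kauffman} produce the braiding and identify it. Section \ref{sec:chaos} gives the chaos decomposition, the moment formula and factoriality. Sections \ref{sec:serre} and \ref{sec:injective} prove injectivity, and Section \ref{sec:existence} constructs the flows. Section \ref{sec:applications} proves Theorem \ref{thm:scalar} and computes the first moments of the new central limit laws.

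\section{Preliminaries and terminology}\label{sec:prelim}

Two subalgebras $\cP_1,\cP_2\supset\cP_0$ are \emph{independent over $\cP_0$} if $E_{\cP_0}(yz)=E_{\cP_0}(y)E_{\cP_0}(z)$ for $y\in\cP_1$ and $z\in\cP_2$. Equivalently, $E_{\cP_2}(\cP_1)\subset\cP_0$. Multiplication then embeds the relative tensor product $L^2(\cP_1)\otimes_{\cP_0}L^2(\cP_2)$ isometrically into $L^2(\cM)$. Hence, for a closed right $\cP_0$-submodule $H\subset L^2(\cP_1)$,
\begin{equation}\label{eq:induce}
\dim(\overline{H\cP_2})_{\cP_2}=\dim H_{\cP_0}.
\end{equation}

\begin{Theorem}[{\cite[Theorem 8.1]{Ko}}]\label{thm:definetti}
Let $(\iota_k)_{k\ge0}$ be a spreadable sequence of trace preserving embeddings of a von Neumann algebra into $\cM$, with tail algebra $\mathcal T$. Then the algebras generated by $\mathcal T$ and two disjoint subfamilies of the $\iota_k$ are independent over $\mathcal T$.
\end{Theorem}

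Fix a Brownian flow $B$. By (iii) and H\"older's inequality, the power series of a product of unitaries $e^{itB^a_I}$ converges in every $L^p$ with $p<\infty$. So polynomials in the increments are dense in these spaces, and a substitution that preserves moments extends to a trace preserving embedding. The next lemma is the central limit argument of \cite{KS}.

\begin{Lemma}\label{lem:scale}
For $I_1<\dots<I_k$, the mixed moments of the normalized increments $|I_j|^{-1/2}B_{I_j}$ do not depend on the intervals. A monomial in which some $I_j$ occurs exactly once has trace zero.
\end{Lemma}

\begin{proof}
Suppose $I_j$ occurs once. By (ii) we may move the later intervals far to the right and replace $B^a_{I_j}$ by the average of $n$ consecutive translates. This average has $L^2$-norm $O(n^{-1/2})$ by (iii), which proves the second claim.

Now cut each $I_j$ into pieces of length $h$ and a shorter remainder. The remainders contribute $O(h^{1/2})$ to any moment. Expand a monomial of length $m$ in the pieces. Every term is $O(h^{m/2})$, and terms in which a piece occurs once vanish. Among the others, only $O(h^{-(m-1)/2})$ contain a piece more than twice. So we may keep just the terms in which each piece occurs twice or not at all.

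In particular, the moment vanishes unless each $I_j$ occurs an even number $2k_j$ of times. By (ii), the value of a remaining term depends only on $h$, on the pairing and on the order of the pieces. There are $\prod_j\binom{\lfloor|I_j|/h\rfloor}{k_j}$ terms for each admissible pairing and order. Thus the moment equals $c(h)\prod_j|I_j|^{k_j}+o(1)$, where $c(h)$ is bounded and does not depend on the intervals.
\end{proof}

Let $g$ be a strictly increasing map with finitely many affine pieces, defined on a finite union $S$ of intervals and half-lines. Jumps are allowed. By Lemma \ref{lem:scale}, there is a trace preserving embedding $\alpha_g\colon\cM_S\to\cM$ with
\[
\alpha_g(B^a_I)=(|I|/|gI|)^{1/2}B^a_{gI}\qquad\text{whenever $g$ is affine on $I$}.
\]
The homeomorphisms of $\Rset$ among these maps form a group $\mathrm{PL}$, which acts on $\cM$ by automorphisms. For $I\subset G$, let $\iota_I\colon\cM\to\cQ\vee\cM_I$ be the isomorphism given by the map that is the identity outside $G$ and sends $G$ affinely onto $I$.

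\begin{Lemma}\label{lem:tail}
\begin{enumerate}
\item[(a)] $\cN=\bigcap_n\cM_{\Rset\setminus[-n,n]}=\cM^{\mathrm{PL}}=\bigcap_I\cM_I$.
\item[(b)] $\bigcap_{u<1}\cM_{\Rset\setminus(0,u]}=\cQ$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) We show that each algebra is contained in the next; clearly the last is contained in the first, and the first in the second. An element $y$ of the second is fixed by all compactly supported elements of $\mathrm{PL}$. Choose $y'\in\cM_{[-n,n]}$ with $\|y-y'\|_2<\varepsilon$. Every $g\in\mathrm{PL}$ agrees on $[-n,n]$ with a compactly supported element, so $\|\alpha_g(y)-y\|_2<2\varepsilon$. Hence $y$ is fixed. If $y$ is fixed, choose $g$ with $g[-n,n]\subset I$. Then $\alpha_g(y')\in\cM_I$ is within $\varepsilon$ of $y$.

(b) Let $g_\varepsilon\in\mathrm{PL}$ be the identity outside $(1-2\varepsilon,1+\varepsilon)$, with $g_\varepsilon(1-\varepsilon)=1$. Then $\alpha_{g_\varepsilon}$ maps the intersection into $\cQ$. By (iii), the algebras $\cM_{\Rset\setminus(1-2\varepsilon,1+\varepsilon]}$ increase to $\cM$. So $\alpha_{g_\varepsilon}\to\mathrm{id}$ pointwise in $L^2$.
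\end{proof}

\begin{Proposition}\label{prop:indep}
\begin{enumerate}
\item[(a)] If $S,S'\subset G$ are disjoint finite unions of intervals, then $\cQ\vee\cM_S$ and $\cQ\vee\cM_{S'}$ are independent over $\cQ$.
\item[(b)] $\cM_G$ and $\cQ$ are independent over $\cN$.
\end{enumerate}
\end{Proposition}

\begin{proof}
For (a), choose consecutive intervals $I_0<I_1<\cdots$ with union $(0,1)$, such that $S$ and $S'$ are unions of these up to the point $1$. The sequence $(\iota_{I_k})$ is spreadable by Lemma \ref{lem:scale}. Its tail algebra is $\cQ$ by Lemma \ref{lem:tail}(b), so Theorem \ref{thm:definetti} applies. For (b), apply that theorem to the translates of $\cM_G$ by the integers $k\ge-n$, and let $n\to\infty$.
\end{proof}

\section{Finite dimension implies braid statistics}\label{sec:braid}

In this section $B$ is ergodic and $d<\infty$. For $I\subset G$ and $\xi\in X$, put
\[
X_I=\iota_I(X),\qquad B_I(\xi)=|I|^{1/2}\iota_I(\xi).
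\]
The expression $B_I(\xi)$ is additive in $I$ and $\cQ$-bimodular in $\xi$, and $B_I(\xi)^*=B_I(\xi^*)$. By Lemma \ref{lem:scale}, $E_\cQ(B_I(\xi))=0$. Tensor powers of $X$ are taken over $\cQ$, and $\Tr$ denotes the canonical trace on the endomorphisms of a right module.

Let $\Gamma\subset\mathrm{PL}$ be the subgroup fixing $G$ pointwise. It acts on $\cQ$, on $X$ and on the $X^{\otimes m}$, and it commutes with the maps $\iota_I$.

\begin{Lemma}\label{lem:ergodic}
Every $\Gamma$-invariant element of $L^1(Z(\cQ))$ is a scalar.
\end{Lemma}

\begin{proof}
Passing to spectral projections, we may assume that the element $z$ is bounded. It is an $L^2$-limit of elements of algebras $\cM_S$ with $S\subset\Rset\setminus[0,1]$ compact. The group $\Gamma$ can move such a set outside any $[-n,n]$. So $z\in\cN$ by Lemma \ref{lem:tail}(a). Being fixed by $\mathrm{PL}$, it commutes with all $\alpha_g(\cQ)$, and these generate $\cM$.
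\end{proof}

Let $X_b$ be the bimodule of all $\xi\in X$ with $\|\xi\|_b:=\|E_\cQ(\xi^*\xi)\|^{1/2}<\infty$.

\begin{Lemma}\label{lem:basis}
The centre valued dimension of $X_\cQ$ is the constant $d$, and left multiplication by $y\in\cQ$ has trace $d\tau(y)$. There are $m_1,\dots,m_L\in X_b$ with
\[
\xi=\sum_jm_jE_\cQ(m_j^*\xi)\quad(\xi\in X_b),\qquad\sum_jE_\cQ(m_jm_j^*)=d.
\]
Moreover $X_b^*=X_b$ and $X_b\subset L^{\infty-}$.
\end{Lemma}

\begin{proof}
The centre valued dimension and the density of the trace $y\mapsto\Tr(y)$ on $\cQ$ are $\Gamma$-invariant elements of $L^1(Z(\cQ))$ with integral $d$. So both equal $d$. By comparison of projections, $X_\cQ$ embeds into $L^2(\cQ)^L$ for an integer $L\ge d$. Let $m_j$ be the projections of the coordinate vectors onto $X$. This gives the first formula. The second follows from $d\tau(y)=\Tr(y)=\sum_j\tau(m_j^*ym_j)$. Together they give $\|\xi^*\|_b\le L\sqrt d\,\|\xi\|_b$.

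For $2<p<\infty$, the Burkholder inequality \cite[Theorem 5.1]{JX} bounds the $L^p$-norm of a sum of martingale differences $y_i$ by a constant times
\[
\max\Big\{\Big(\sum\|y_i\|_p^p\Big)^{1/p},\
\Big\|\sum E_{i-1}(y_i^*y_i)\Big\|_{p/2}^{1/2},\
\Big\|\sum E_{i-1}(y_iy_i^*)\Big\|_{p/2}^{1/2}\Big\}.
\]
Let $\xi\in X_b\cap L^{\infty-}$, and apply this to $\xi=\sum_iB_{I_i}(\xi)$, where $G$ is cut into $n$ equal parts. The first term is $n^{1/p-1/2}\|\xi\|_p$. Letting $n\to\infty$ and using Proposition \ref{prop:indep}(a), we obtain $\|\xi\|_p\le c_p\|\xi\|_b$.

Finally, let $\|\xi\|_b\le1$. Choose $\xi_n\in X\cap L^{\infty-}$ converging to $\xi$ in $L^2$, and let $p_n$ be the spectral projection of $E_\cQ(\xi_n^*\xi_n)$ for $[0,2]$. Then $\tau(p_n)\to1$, so $\xi_np_n\to\xi$ in $L^2$. Since $\|\xi_np_n\|_p\le\sqrt2\,c_p$, we have $\xi\in L^p$.
\end{proof}

Thus $X_b$ is finitely generated and projective. Its algebraic tensor powers $X_b^{\otimes m}$ are the spaces of bounded vectors in $X^{\otimes m}$, and bounded bimodule maps preserve them. We can therefore compute with finite sums in the algebra $L^{\infty-}$.

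The vector $r=\sum_jm_j\otimes m_j^*$ defines a bimodule map $r\colon L^2(\cQ)\to X\otimes X$. Lemma \ref{lem:basis} gives
\begin{equation}\label{eq:cup}
r^*(\xi\otimes\eta)=E_\cQ(\xi\eta),\quad r^*r=d,\quad
(r^*\otimes1)(1\otimes r)=(1\otimes r^*)(r\otimes1)=1.
\end{equation}
A subscript $j$ on $r^*$, or on an endomorphism of $X\otimes X$, means that it acts on the legs $j$ and $j+1$. We write $(B_I\cdot B_J)(\xi\otimes\eta)=B_I(\xi)B_J(\eta)$.

\begin{Proposition}\label{prop:braid}
There is a unique unitary bimodule map $R$ on $X\otimes X$ such that
\begin{equation}\label{eq:exchange}
B_J\cdot B_I=(B_I\cdot B_J)\circ R\qquad\text{for all intervals $I<J$ in $G$}.
\end{equation}
It is $\Gamma$-equivariant and satisfies
\begin{equation}\label{eq:tangle}
R_1R_2R_1=R_2R_1R_2,\qquad r_1^*R_2R_1=r_2^*,\qquad r_2^*R_1R_2=r_1^*.
\end{equation}
\end{Proposition}

\begin{proof}
For any interval $I$, put $\cQ_I=\cM_{\Rset\setminus I}$ and let $Y_I$ be the closed $\cQ_I$-bimodule generated by the $B^a_I$. The pair $(\cQ_I,Y_I)$ is the image of $(\cQ,X)$ under an element of $\mathrm{PL}$. So $Y_I$ has dimension $d$ over $\cQ_I$.

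Now take $I=(0,\frac12]$ and $J=(\frac12,1]$. By \eqref{eq:induce}, the submodule $\overline{X_I\cQ_I}$ of $Y_I$ also has dimension $d$. Since $d$ is finite, the two coincide. Taking adjoints, we get
\[
Y_I=\overline{X_I\cQ_I}=\overline{\cQ_IX_I},\qquad\text{and likewise}\qquad
Y_J=\overline{X_J\cQ_J}=\overline{\cQ_JX_J}.
\]
Inside $L^2(\cQ_J)\otimes_\cQ L^2(\cQ_I)\subset L^2(\cM)$, this says $Y_I=X_I\otimes L^2(\cQ_I)$ and $Y_J=L^2(\cQ_J)\otimes X_J$. Hence $Y_I\cap Y_J=X_I\otimes X_J$. Interchanging $I$ and $J$ gives $Y_I\cap Y_J=X_J\otimes X_I$. So $B_I\cdot B_J$ and $B_J\cdot B_I$, which are the same multiple of isometries, have the same range. This defines $R$. The embeddings $\alpha_g$ carry \eqref{eq:exchange} to all $I<J$, and uniqueness gives equivariance.

Sorting a product over three intervals in the two possible ways gives the braid relation. For $I<J$ we have $B_J\cdot B_I\cdot B_I=(B_I\cdot B_I\cdot B_J)\circ R_2R_1$. Applying $E_{\cQ\vee\cM_J}$ gives $r_2^*=r_1^*R_2R_1$. The last identity follows in the same way from $B_J\cdot B_J\cdot B_I$.
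\end{proof}

\section{Dimension less than two implies Kauffman's relation}\label{sec:kauffman}

From here through Section \ref{sec:injective}, $B$ is ergodic and $d<2$.

The $\Gamma$-invariant subbimodules of the $X^{\otimes m}$, with direct sums and $\Gamma$-equivariant bimodule maps, form a C*-tensor category $\mathscr C$. Its unit is simple by Lemma \ref{lem:ergodic}, and $X$ is selfconjugate by \eqref{eq:cup}. We use the dimension theory of \cite{LR}. Every nonzero object has dimension at least $1$, and $X$ has dimension at most $r^*r=d<2$. So $X$ is simple, $r$ is a standard solution of the conjugate equations, and $X$ has dimension $d$. The categorical trace, obtained by closing all strands with $r$ and $r^*$, is $\Tr$.

Since $X$ is simple, $Rr=\kappa r$ for some $\kappa$ with $|\kappa|=1$. Put $T=rr^*$.

\begin{Proposition}\label{prop:skein}
We have $d=2\cos(\pi/n)$ for an integer $n\ge3$, and $R=A+A^{-1}T$ for some $A$ with $|A|=1$ and $d=-A^2-A^{-2}$. If $d=1$, then $R=\pm1$. If $d>1$, then $R$ has the eigenvalues $A$ and $\kappa=-A^{-3}$, and neither equals $\pm1$.
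\end{Proposition}

\begin{proof}
Let $\mathscr C_0$ be the C*-tensor subcategory generated by $r$ and $R$. By \eqref{eq:tangle}, $R$ defines a braiding on it. The principal graph of $X$ in $\mathscr C_0$ has the positive eigenvector given by the dimensions, with eigenvalue $d<2$. So it is a Dynkin diagram of type $A$, $D$ or $E$, and $d=2\cos(\pi/n)$ with $n$ its Coxeter number \cite[Chapter 1]{GHJ}. Write $[k]=\sin(k\pi/n)/\sin(\pi/n)$.

We claim that $X\otimes X$ has at most two simple summands in $\mathscr C_0$. Otherwise $X$ is the branch vertex. The end of a leg of length $l$ then has dimension $[2]/[l+1]$. In types $D$ and $E$ we have $l+1\le n/2$, so this dimension is less than $1$ unless $l=1$. Hence the graph is $D_4$ and $d=\sqrt3$. The three summands of $X\otimes X$ are invertible and form a group of order three.

For such a summand $V$, the object $V\otimes X$ is simple. So the double braiding of $V$ with $X$ is a scalar $\chi(V)$, and $\chi(V)^3=1$. The double braiding of $V$ with $X\otimes X$ is $\chi(V)^2$. As $X\otimes X$ contains the unit, $\chi(V)^2=1$. Thus $\chi=1$, and the double braiding of $X\otimes X$ with $X$ is trivial. This means $R_2R_1^2R_2=1$, that is, $R_1^2=R_2^{-2}$. Closing the third strand shows that $R^2$ is a scalar. Therefore $|\Tr R|\in\{1,3\}$. But \eqref{eq:tangle} gives
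\[
r_2^*R_1(1\otimes r)=r_1^*R_2^{-1}(1\otimes r)=\kappa^{-1},
\]
so $|\Tr R|=d=\sqrt3$. This contradiction proves the claim.

It follows that $R=A+A'T$ for some scalars $A,A'$. From $r_1^*R_2=r_2^*R_1^{-1}$ and \eqref{eq:cup} we get $R^{-1}=A'+AT$. If $d>1$, then $1$ and $T$ are linearly independent. So $AA'=1$ and $A^2+A^{-2}+d=0$. The eigenvalues are $A$ and $A+dA^{-1}=-A^{-3}$. If one of them were $\pm1$, then $A^6=1$ and $d\in\{1,-2\}$. If $d=1$, then $T=1$ and $R=R^{-1}$ is a scalar, so we can take $A=\pm e^{i\pi/3}$.
\end{proof}

This proves Theorem \ref{thm:main}(a).

\section{Chaos decomposition and the moment formula}\label{sec:chaos}

We now show that $X$ and $R$ determine the flow. Let $\Delta_k=\{t\in G^k:t_1<\dots<t_k\}$, and put
\[
\cF=\bigoplus_{k\ge0}L^2(\Delta_k;X^{\otimes k}),\qquad X^{\otimes0}=L^2(\cQ).
\]
Let $\cF_{\le k}$ be the sum of the components of degree at most $k$. For $\xi\in X_b$ and $f$ of degree $k$, define
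\begin{align*}
(a_I^+(\xi)f)(t_1,\dots,t_{k+1})&=\sum_{j}1_I(t_j)\,R_{j-1}\cdots R_1\big(\xi\otimes f(t_1,\dots,\widehat{t_j},\dots,t_{k+1})\big),\\
(a_I^-(\xi)f)(t_1,\dots,t_{k-1})&=\int_I r_j^*R_{j-1}\cdots R_1\big(\xi\otimes f(t_1,\dots,t_{j-1},t,t_j,\dots,t_{k-1})\big)\,dt.
\end{align*}
In the second line $j$ is determined by $t_{j-1}<t<t_j$. By \eqref{eq:tangle}, we have $r_j^*R_{j-1}\cdots R_1=r_1^*R_2^{-1}\cdots R_j^{-1}$. This shows that $a_I^-(\xi)$ is the adjoint of $a_I^+(\xi^*)$.

Let $N_I$ be multiplication by the number of $t_j$ lying in $I$. The Cauchy--Schwarz inequality, applied to the sum over $j$, gives
\[
\|a_I^+(\xi)f\|^2\le|I|\,\|\xi\|_b^2\,\langle(N_I+1)f,f\rangle .
\]
Since $a_I^+(\xi)$ raises $N_I$ by one, taking adjoints yields
\begin{equation}\label{eq:number}
\|(a_I^+(\xi)+a_I^-(\xi))f\|^2\le C_\xi\,|I|\,\langle(N_I+1)f,f\rangle .
\end{equation}

\begin{Proposition}\label{prop:chaos}
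There is a unitary $\cF\to L^2(\cM)$ with
\[
1_{I_1\times\dots\times I_k}\,\xi_1\otimes\dots\otimes\xi_k\longmapsto B_{I_1}(\xi_1)\cdots B_{I_k}(\xi_k)\qquad(I_1<\dots<I_k,\ \xi_j\in X_b).
\]
Under this identification, left multiplication by $B_I(\xi)$, $\xi\in X_b$, equals $a_I^+(\xi)+a_I^-(\xi)$ on each $\cF_{\le k}$.
\end{Proposition}

\begin{proof}
The map is consistent under subdivision of intervals. It is isometric by Proposition \ref{prop:indep}(a) and because the increments are centred. The elementary vectors on the left span a dense subspace.

Cut $I$ into $n$ equal parts $J_i$. The elements $B_{J_i}(\xi)B_{J_i}(\eta)-|J_i|E_\cQ(\xi\eta)$ are mutually orthogonal and have $L^2$-norm $O(1/n)$. Sorting the other terms of $B_I(\xi)B_I(\eta)$ by \eqref{eq:exchange}, we obtain the It\^o formula
\[
B_I(\xi)B_I(\eta)=|I|\,r^*(\xi\otimes\eta)+\lim_{n\to\infty}\sum_{i<l}(B_{J_i}\cdot B_{J_l})\big((1+R)(\xi\otimes\eta)\big)
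\]
in $L^2$. By independence, the convergence persists after multiplication by increments of bounded vectors over distinct intervals disjoint from $I$.

To check the formula for $B_I(\xi)$ on an elementary vector, we may subdivide and assume that $I$ is disjoint from all $I_j$ or equal to one of them. In the first case, move $B_I(\xi)$ to its place by \eqref{eq:exchange}. In the second case, move it next to $B_{I_j}(\xi_j)$ and apply the It\^o formula. The result is $a_I^++a_I^-$ in both cases. By \eqref{eq:number} and closedness, the identity extends to $\cF_{\le k}$. The range of the isometry therefore contains all polynomials in $\cQ$ and the $B_I(\xi)$, so it is $L^2(\cM)$.
\end{proof}

The original generators are recovered from bounded vectors as follows. The element $\sum_aE_\cQ((B^a_G)^2)$ is affiliated with $\cN$ by Proposition \ref{prop:indep}(b). If $p_l\in\cN$ is its spectral projection for $[0,l]$, then
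\begin{equation}\label{eq:cutoff}
\xi^a_l:=p_lB^a_Gp_l\in X_b,\qquad B_I(\xi^a_l)=p_lB^a_Ip_l\to B^a_I\quad\text{in $L^p$ for all $p<\infty$}.
\end{equation}

A noncrossing pairing of $m$ points defines a map $X_b^{\otimes m}\to\cQ$ by nested applications of $r^*$. Thus $\langle\pi,t\rangle$ also defines such a map. Our convention is that $R=A+A^{-1}T$ is the crossing in which the strand entering on the left passes over.

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
We claim that, for intervals in $G$ and $\xi_j\in X_b$,
\begin{equation}\label{eq:wick}
E_\cQ\big(B_{I_1}(\xi_1)\cdots B_{I_m}(\xi_m)\big)=\sum_\pi\int_{I(\pi)}\langle\pi,t\rangle(\xi_1\otimes\dots\otimes\xi_m)\,dt.
\end{equation}
Apply the operators $a^++a^-$ successively to $1\in L^2(\cQ)$ and take the component of degree zero. Each term matches every creation with a subsequent annihilation at the same time. So it determines $\pi$ and $t\in I(\pi)$. The integrand is a composition of crossings and caps, in which each entering strand passes over exactly the strands with earlier times. This is a diagram of $\pi$ with simple arcs layered by $t$. The Kauffman bracket is invariant under regular isotopy \cite{Kau}, so its value is $\langle\pi,t\rangle$. This proves \eqref{eq:wick}.

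If $d=1$, then $R=R^{-1}$, so $\langle\pi,t\rangle$ does not depend on $t$. By \eqref{eq:cutoff} and rescaling, the flow is exchangeable. Conversely, if it is exchangeable, there is an automorphism fixing $\cQ$ that interchanges the two halves of $G$. Applying it to \eqref{eq:exchange} gives $R^2=1$. So $d=1$ by Proposition \ref{prop:skein}.
\end{proof}

\begin{Proposition}\label{prop:factor}
If $d>1$, then $\cM$ is a $\mathrm{II}_1$ factor.
\end{Proposition}

\begin{proof}
The subbimodule of $X$ generated by the $\cQ$-central vectors is $\Gamma$-invariant, so it is $0$ or $X$. It is a direct sum of bimodules $pL^2(\cQ)$ with $p$ central, so its centre valued dimension takes integer values. Since $1<d<2$, it is $0$. Hence no $Y_I$ has a nonzero $\cQ_I$-central vector.

Let $z\in Z(\cM)$. Its projection onto $Y_I$ is central, hence zero. Every elementary vector $B_{I_1}(\xi_1)\cdots B_{I_k}(\xi_k)$ with $k\ge1$ lies in $Y_{I_1}$. So $z\in\cQ$ by Proposition \ref{prop:chaos}. The same applies to all $\alpha_g(z)$, whence $z\in\cM_{\Rset\setminus I}$ for all $I$. Thus $z\in\cN\cap Z(\cM)=\Cset$. Finally, $\cF$ is infinite dimensional.
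\end{proof}

\section{Serre relations and growth}\label{sec:serre}

In this section $d>1$. We study the products of components of a single increment,
\[
\mu_I^m\colon X_b^{\otimes m}\to L^{\infty-},\qquad
\mu_I^m(\xi_1\otimes\dots\otimes\xi_m)=B_I(\xi_1)\cdots B_I(\xi_m).
\]
For a permutation $\sigma$, let $R_\sigma$ be the product of the $R_j$ along a reduced word for $\sigma$. The \emph{braided symmetrizer} $S_m=\sum_{\sigma}R_\sigma$ belongs to the finite dimensional C*-algebra $\mathcal A_m$ generated by $1,T_1,\dots,T_{m-1}$. Let $\Pi_m\in\mathcal A_m$ be the projection onto $(\ker S_m)^\perp$.

\begin{Lemma}\label{lem:relations}
$\mu_I^m=\mu_I^m\circ\Pi_m$ for all $m$ and $I$.
\end{Lemma}

\begin{proof}
For $m\le2$ we have $\Pi_m=1$, since $-1$ is not an eigenvalue of $R$. Let $m\ge3$ and use induction. Choose $S_j^+\in\mathcal A_j$ with $S_j^+S_j=\Pi_j$.

Let $I<J$ be the two halves of $G$. Expand $B_G=B_I+B_J$, and move the factors belonging to $I$ to the left by \eqref{eq:exchange}. This gives
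\[
\mu_G^m=\sum_{j=0}^m(\mu_I^j\cdot\mu_J^{m-j})\circ S_{j,m-j}.
\]
Here $S_{j,m-j}$ is the sum of the $R_\sigma$ over the permutations that move $j$ of the legs to the front and preserve the order within both groups. These are the minimal coset representatives, so $S_m=(S_j\otimes S_{m-j})S_{j,m-j}$. By induction, the summand with index $0<j<m$ equals
\[
(\mu_I^j\cdot\mu_J^{m-j})\circ(S_j^+\otimes S_{m-j}^+)\,S_m.
\]
So if $S_m\zeta=0$, then $\mu_G^m(\zeta)=\mu_I^m(\zeta)+\mu_J^m(\zeta)$. But $\mu_I^m(\zeta)=|I|^{m/2}\iota_I(\mu_G^m(\zeta))$ for every interval $I\subset G$. Hence $\|\mu_G^m(\zeta)\|_2\le2^{1-m/2}\|\mu_G^m(\zeta)\|_2$. As $m\ge3$, all the $\mu^m_I(\zeta)$ vanish.
\end{proof}

\begin{Proposition}\label{prop:growth}
There is a constant $\gamma$ such that $\Tr(\Pi_m)\le e^{\gamma\sqrt m}$ for all $m$.
\end{Proposition}

\begin{proof}
We first pass to a generic parameter, using standard facts about the Temperley--Lieb algebra \cite{GHJ,RS}. The algebra $\mathcal A_m$ is its quotient by the kernel of the Markov trace. The simple summands of $\mathcal A_m$ are indexed by numbers $j$ of through strands. The $j$-th summand acts irreducibly on a quotient of the standard module $W_{m,j}$, and its minimal projections have trace $[j+1]\le j+1$. Hence
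\[
\Tr(\Pi_m)\le\sum_j(j+1)\operatorname{rank}(S_m|W_{m,j}).
\]
In the diagram basis, the entries of $S_m|W_{m,j}$ are integral Laurent polynomials in $A$. So the ranks can only increase if $A$ is replaced by a transcendental number $a$. For this parameter, the spin representation on $(\Cset^2)^{\otimes m}$ is the direct sum of $j+1$ copies of each $W_{m,j}$. It therefore suffices to bound the rank of $S_m$ in the spin representation.

Let $U$ be the Hopf algebra generated by commuting invertible group-like elements $K_x,K_y$ and by elements $x,y$, with
\begin{gather*}
K_xx=a\,xK_x,\quad K_xy=a^{-2}yK_x,\quad K_yx=a^{-2}xK_y,\quad K_yy=a^4yK_y,\\
\Delta x=x\otimes1+K_x\otimes x,\qquad\Delta y=y\otimes1+K_y\otimes y,\qquad
\ad(y)^2x=0=\ad(x)^5y.
\end{gather*}
This is the quantized Borel algebra for the Cartan matrix $\left(\begin{smallmatrix}2&-4\\-1&2\end{smallmatrix}\right)$, which is of affine type $A_2^{(2)}$. The subalgebra $U^+$ generated by $x$ and $y$ has the same graded dimensions as the enveloping algebra of the positive part $\mathfrak n_+$ of this Kac--Moody algebra \cite[Theorem 33.1.3]{Lu}. By the loop realization \cite[Chapter 8]{Kac}, the subspaces of $\mathfrak n_+$ of fixed height have bounded dimension. The Poincar\'e--Birkhoff--Witt theorem and the usual bound for the partition function now show that the part of $U^+$ of degree at most $2m$ has dimension $e^{O(\sqrt m)}$.

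Let $H$ be the Hopf subalgebra generated by $y,K_x^{\pm1},K_y^{\pm1}$. Setting $x=0$ defines a Hopf projection $p\colon U\to H$. By Radford's theorem \cite{Ra}, \cite[Section 1]{AS}, the coinvariants
\[
\mathcal K=\{u\in U:(\mathrm{id}\otimes p)\Delta u=u\otimes1\}
\]
form a Hopf algebra in the category of Yetter--Drinfeld modules over $H$. The action is the adjoint one, and the coaction is $\delta=(p\otimes\mathrm{id})\Delta$. The degree in $x$ makes $\mathcal K$ a connected graded Hopf algebra.

Put $v_0=x$ and $v_1=\ad(y)x=yx-a^{-2}xy$. Then
\[
\Delta v_1=v_1\otimes1+K_yK_x\otimes v_1+(1-a^{-4})\,yK_x\otimes v_0,\qquad\ad(y)v_1=0.
\]
So $V=\operatorname{span}\{v_0,v_1\}$ is a Yetter--Drinfeld submodule of the degree one part of $\mathcal K$. Omitting tensor signs, its braiding $c(v\otimes w)=\ad(v_{(-1)})w\otimes v_{(0)}$ is
\begin{align*}
c(v_0v_0)&=a\,v_0v_0,&c(v_0v_1)&=a^{-1}v_1v_0,\\
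c(v_1v_1)&=a\,v_1v_1,&c(v_1v_0)&=a^{-1}v_0v_1+(a-a^{-3})v_1v_0.
\end{align*}
Thus $c=a+a^{-1}T$, where $T$ annihilates $v_0v_0$ and $v_1v_1$, and
\[
T(v_0v_1)=v_1v_0-a^2v_0v_1,\qquad T(v_1v_0)=v_0v_1-a^{-2}v_1v_0.
\]
This is the spin representation.

Multiply $m$ elements of $V$ in $\mathcal K$, apply the iterated coproduct, and take the component of degree $(1,\dots,1)$. Since the elements of $V$ are primitive, the resulting map is $S_m$; see \cite[Section 2]{AS}. So the rank of $S_m$ on $V^{\otimes m}$ is at most the dimension of the span of these products. They lie in $U^+$ and have degree at most $2m$.
\end{proof}

\section{Slow growth implies injectivity}\label{sec:injective}

By \eqref{eq:number}, an increment has norm $O(\sqrt k)$ on $\cF_{\le k}$. For Bose statistics this order is attained when all particles occupy the same state. We need to know that it is not attained otherwise.

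\begin{Lemma}\label{lem:condensation}
If $d>1$ and $\xi\in X_b$, then the norm of $B_I(\xi)$ on $\cF_{\le k}$ is $o(\sqrt k)$.
\end{Lemma}

\begin{proof}
Choose arbitrary unit vectors $\psi_k\in\cF_{\le k}$ and a free ultrafilter $\omega$. Extend $1_I\mapsto B_I(\xi)$ to a linear map $h\mapsto B(h,\xi)$ on step functions, and put
\[
\Lambda(h,h')=\lim_{k\to\omega}\frac1k\sum_{j=1}^L\big\langle B(h,m_j^*)\psi_k,\,B(h',m_j^*)\psi_k\big\rangle .
\]
Let $h_1,\dots,h_n$ be the $L^2$-normalized indicator functions of a partition of $G$ into intervals $I_i$. Since $\sum_iN_{I_i}\le k$ on $\cF_{\le k}$, the estimate \eqref{eq:number} bounds $\sum_i\Lambda(h_i,h_i)$ by a constant that does not depend on the partition. Hence $\Lambda(h,h')=\langle\rho h,h'\rangle$ for a positive trace class operator $\rho$ on $L^2(G)$.

For $I<J$, evaluating \eqref{eq:exchange} at $r$ gives
\[
\sum_jB_J(m_j)B_I(m_j^*)=\kappa\sum_jB_I(m_j)B_J(m_j^*).
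\]
So $\Lambda(1_I,1_J)=\kappa\Lambda(1_J,1_I)$. Take the partition into $n$ equal parts. Let $V_n$ be the partial isometry with $V_nh_i=h_{i+1}$ for $i<n$ that vanishes on the orthogonal complement of these vectors. Then $\Tr(\rho V_n^*)=\kappa\Tr(\rho V_n)$. Both $V_n$ and $V_n^*$ tend weakly to $1$, so $\Tr\rho=\kappa\Tr\rho$. As $\kappa\ne1$, we conclude that $\rho=0$. This proves the lemma for $\xi=m_j^*$, and $X_b=\sum_j\cQ m_j^*$.
\end{proof}

The next criterion adapts the weight method of \cite{KV} to unbounded generators.

\begin{Proposition}\label{prop:criterion}
Let the tracial von Neumann algebra $\cP$ be generated by an injective subalgebra $\cN$ and selfadjoint elements $y_1,\dots,y_s\in L^{\infty-}(\cP)$. Let $F_k\subset L^2(\cP)$ be the closed span of the words in $\cN$ and the $y_i$ with at most $k$ letters $y_i$. Suppose that, for $k\ge1$,
\[
\|y_i|_{F_k}\|\le\beta_k\sqrt k,\qquad\dim(F_k)_\cN\le e^{\gamma_k\sqrt k},
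\]
where the sequences $(\beta_k)$ and $(\gamma_k)$ are bounded and one of them tends to $0$. Then $\cP$ is injective.
\end{Proposition}

\begin{proof}
The space $\bigcup_kF_k$ consists of entire analytic vectors for each $y_i$. Its closure is invariant under $\cN$ and all $e^{ity_i}$, so it is $L^2(\cP)$. By Nelson's theorem, $\bigcup_kF_k$ is a core for each $y_i$.

Let $q_k$ be the projection onto $F_k\ominus F_{k-1}$, with $F_{-1}=0$. It belongs to the basic construction $\langle\cP,e_\cN\rangle$ and commutes with $\cN$, and $q_0=e_\cN$. Selfadjointness gives $q_ly_iq_k=0$ for $|l-k|>1$.

Given a small $\varepsilon>0$, choose $\beta,\gamma>0$ with $\beta\gamma\le\varepsilon$, and $k_0\ge\gamma^2$, such that $\beta_k\le\beta$ and $\gamma_k\le\gamma$ for $k\ge k_0$. Put
\[
\lambda_k=\gamma\sqrt{\max(k,k_0)},\qquad D=\sum_ke^{-\lambda_k}q_k.
\]
Then $\Tr(D^2)<\infty$. For $y=y_i$, the operator $z=D^{-1}yD-y$ has only the blocks
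\[
(e^{\lambda_{k+1}-\lambda_k}-1)\,q_{k+1}yq_k,\qquad(e^{\lambda_k-\lambda_{k+1}}-1)\,q_kyq_{k+1}\qquad(k\ge k_0).
\]
Each has norm at most $(\gamma/\sqrt k)\,\beta\sqrt k$, so $\|z\|\le2\varepsilon$. The identity $yD=D(y+z)$ holds on a core, and therefore $e^{ity}D=De^{it(y+z)}$. For $u=e^{ity}$ with $|t|\le1$, the perturbation series now gives
\begin{equation}\label{eq:quasi}
uDu^*=Dv,\qquad v\in\langle\cP,e_\cN\rangle,\quad\|v-1\|\le\eta:=e^{2\varepsilon}-1.
\end{equation}
The same holds for unitaries $u\in\cN$, with $v=1$.

Define $b\in L^1(\cP)$ by $\tau(bx)=\Tr(D^2x)$ for $x\in\cP$. Then $b\ge e^{-2\lambda_0}$. The vector $\zeta=b^{-1/2}D$ satisfies $\Tr(\zeta^*x\zeta)=\tau(x)$ for $x\in\cP$. Put $b_u=ubu^*$. Since $uD^2u^*=Dvv^*D$, we have
\[
(1-\eta)^2b\le b_u\le(1+\eta)^2b.
\]
So $c=b_u^{-1/2}b^{1/2}$ has norm at most $(1-\eta)^{-1}$. Operator monotonicity of the square root gives
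\[
\tau(c)=\tau(b_u^{-1/4}b^{1/2}b_u^{-1/4})\ge(1+\eta)^{-1}.
\]
Hence $\|c-1\|_2^2\le(1-\eta)^{-2}-2(1+\eta)^{-1}+1$. By \eqref{eq:quasi} we have $u\zeta u^*=c\zeta v$, and thus
\[
\|u\zeta u^*-\zeta\|_{2,\Tr}\le(1+\eta)\|c-1\|_2+\eta\longrightarrow0\qquad(\varepsilon\to0).
\]

Let $\varphi$ be a limit point of the states $\Tr(\zeta^*\,\cdot\,\zeta)$ on $\langle\cP,e_\cN\rangle$. It restricts to $\tau$ on $\cP$ and is invariant under a set of unitaries generating $\cP$. By the Cauchy--Schwarz inequality, it is $\cP$-central. Such a state yields a conditional expectation from $\langle\cP,e_\cN\rangle$ onto $\cP$, as in \cite{Co}. The basic construction is the commutant of a normal representation of $\cN^{\mathrm{op}}$, so it is injective. Hence $\cP$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(c)]
Factoriality is Proposition \ref{prop:factor}. If $\cM$ is injective, then so is $\cN$.

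Suppose that $\cN$ is injective. Cut $G$ into $\ell=2^l$ equal intervals $I_1<\dots<I_\ell$. Let $\cP_l\subset\cM_G$ be generated by $\cN$ and the elements $B_{I_j}(\xi^a_l)$ from \eqref{eq:cutoff}. We apply Proposition \ref{prop:criterion} to these generators.

We have $F_k\subset\cF_{\le k}$. So $(\beta_k)$ can be chosen bounded by \eqref{eq:number}, and tending to $0$ if $d>1$ by Lemma \ref{lem:condensation}. Next, \eqref{eq:induce} and Proposition \ref{prop:indep}(b) give $\dim(F_k)_\cN=\dim(\overline{F_k\cQ})_\cQ$. By \eqref{eq:exchange}, the module $\overline{F_k\cQ}$ lies in the closed span of the ranges of the right module maps
\[
\mu_{I_1}^{k_1}\cdot\ldots\cdot\mu_{I_\ell}^{k_\ell},\qquad k_1+\dots+k_\ell\le k.
\]
If $d=1$, the closure of each range has dimension at most $1$. The growth is then polynomial, and we can take $\gamma_k\to0$. If $d>1$, Lemma \ref{lem:relations} and Proposition \ref{prop:growth} bound each of these dimensions by
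\[
\Tr(\Pi_{k_1}\otimes\dots\otimes\Pi_{k_\ell})=\prod_j\Tr(\Pi_{k_j})\le e^{\gamma\sqrt{\ell k}}.
\]
There are at most $(k+1)^\ell$ ranges, so $(\gamma_k)$ can be chosen bounded.

In both cases $\cP_l$ is injective. These algebras increase to $\cM_G$, and the algebras $\cM_{(-n,n]}\cong\cM_G$ increase to $\cM$. So $\cM$ is injective.
\end{proof}

\section{Existence of the flows}\label{sec:existence}

Fix $n\ge3$, $d=2\cos(\pi/n)$, and $A$ with $d=-A^2-A^{-2}$. We use the path with $n-1$ vertices. For odd $n$ we also allow its quotient by the flip, a path with one loop at an end vertex. Both graphs have a positive eigenvector $(w_v)$ with eigenvalue $d$, which we normalize by $\sum_vw_v=1$. An oriented edge $e$ has a source $s(e)$, a target $t(e)$ and a reverse $\bar e$. The loop counts as one oriented edge, equal to its reverse.

Let $\cN_0=\bigoplus_v\Cset p_v$ with $\tau(p_v)=w_v$. Let $X_0$ be the $\cN_0$-bimodule spanned by the oriented edges, with $p_{s(e)}e=e=ep_{t(e)}$ and $e^*=\bar e$. Define
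\[
r^*(e\otimes f)=\delta_{f,\bar e}\,(w_{t(e)}/w_{s(e)})^{1/2}\,p_{s(e)},\qquad
\langle\xi,\eta\rangle_{\cN_0}=r^*(\xi^*\otimes\eta).
\]
The vectors $m_e=(w_{t(e)}/w_{s(e)})^{1/4}e$ form a basis, and the adjoint of $r^*$ is $r=\sum_em_e\otimes m_e^*$. The zigzag identities in \eqref{eq:cup} hold, and the eigenvector equation gives $r^*r=d$. Also
\begin{equation}\label{eq:sym}
\tau(r^*(\xi\otimes\eta))=\tau(r^*(\eta\otimes\xi)).
\end{equation}
The operator $R=A+A^{-1}rr^*$ is unitary and satisfies \eqref{eq:tangle}.

\begin{proof}[Proof of Theorem \ref{thm:main}(d)]
Form the Fock space of Section \ref{sec:chaos} from $(\cN_0,X_0,R)$, with time set $\Rset$ in place of $G$. Define $B_I(\xi)=a_I^+(\xi)+a_I^-(\xi)$. The estimate \eqref{eq:number} holds, and the calculation leading to \eqref{eq:wick} gives the $\cN_0$-valued vacuum expectations.

The vacuum state is tracial on polynomials. Indeed, rotating the disc by one boundary point carries layered diagrams to layered diagrams and commutes with Kauffman's rule. By \eqref{eq:sym}, the trace of a noncrossing pairing does not change if the pairing and its arguments are rotated together.

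By \eqref{eq:number}, all vectors of finite degree are entire analytic for the real and imaginary parts of the $B_I(e)$. So these operators are essentially selfadjoint. Let $\cM$ be generated by their closures and $\cN_0$ on the cyclic subspace of the vacuum. Expanding exponentials shows that the vacuum state is a trace on $\cM$. It is faithful because the vacuum is cyclic. Conditions (i), (ii) and (iii) of Definition \ref{def:flow} follow from the definition, \eqref{eq:wick} and \eqref{eq:number}, respectively.

Cut an interval $I$ into equal parts $J_i$. As the mesh tends to zero,
\[
\sum_iB_{J_i}(e)B_{J_i}(\bar e)\longrightarrow|I|\,r^*(e\otimes\bar e)\quad\text{in }L^2,
\]
because the component of degree two is a bounded function supported near the diagonal. So $\cN_0\subset\cM_I$ for every $I$. In particular, the increments generate $\cM$. The space $L^2(\cM_I)$ consists of functions all of whose times lie in $I$. Hence the tail algebra is $\cN_0$, by Lemma \ref{lem:tail}(a). Since the graph is connected, only scalars in $\cN_0$ commute with all $B_I(e)$. So the flow is ergodic.

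The relation \eqref{eq:exchange} holds on $X_0\otimes X_0$ for all $I<J$ in $\Rset$. In fact, by \eqref{eq:wick} its two sides have the same trace against every polynomial, since the additional crossing is the one prescribed by the times. Thus every increment outside $G$ can be moved to the right of $B_G(X_0)$. It follows that
\[
X=\overline{B_G(X_0)\cQ}\cong X_0\otimes_{\cN_0}L^2(\cQ),
\]
where we used Proposition \ref{prop:indep}(b). The dimension of the flow is therefore
\[
\dim(X_0)_{\cN_0}=\sum_ew_{t(e)}=d\sum_vw_v=d.
\]
Its operator $R$ extends the given one, so its parameter is $A$. For $n\ge4$, part (c) shows that $\cM$ is an injective $\mathrm{II}_1$ factor, and its predual is separable. So $\cM\cong\cR$ by Connes' theorem \cite{Co}.
\end{proof}

\section{Some applications and outlook}\label{sec:applications}

\subsection{Selfadjoint flows with trivial tail}

\begin{proof}[Proof of Theorem \ref{thm:scalar}]
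Let $B$ be such a flow, and put $\xi=B_G$. By Proposition \ref{prop:indep}(b), $E_\cQ(\xi^2)=1$. So $\xi\in X_b$, and every noncrossing pairing takes the value $1$ on $\xi\otimes\dots\otimes\xi$. Thus \eqref{eq:wick}, after rescaling time, becomes \eqref{eq:scalar}. In particular,
\begin{equation}\label{eq:fourth}
\tau(B_G^4)=2+q,\qquad\text{where } q=A+A^{-1}\text{ and } d=2-q^2.
\end{equation}

We show that $n$ is odd. For $k\le n-1$, let $f_k$ be the Jones--Wenzl idempotent. The number $s_k=\langle f_k\xi^{\otimes k},\xi^{\otimes k}\rangle$ is the sum of its coefficients in the diagram basis. We use the recursion \cite{FK}
\[
f_k=(f_{k-1}\otimes1)\sum_{j=1}^k(-1)^{k-j}\frac{[j]}{[k]}\,T_{k-1}T_{k-2}\cdots T_j,
\]
where the product is empty for $j=k$. No closed loops arise when the diagrams on the right are multiplied. With $\theta=\pi/n$, it follows that
\[
s_k=s_{k-1}\sum_{j=1}^k(-1)^{k-j}\frac{[j]}{[k]}
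=s_{k-1}\,\frac{\sin((k+\frac12)\theta)-(-1)^k\sin(\theta/2)}{2\cos(\theta/2)\sin(k\theta)}.
\]
The last factor is positive for $k\le n-2$. For $k=n-1$ it vanishes exactly when $n$ is odd. But $f_{n-1}$ acts as zero, since it acts as a projection of trace $[n]=0$. So $n$ is odd.

Conversely, let $n$ be odd. Take the flow of Section \ref{sec:existence} on the graph with a loop $e$ at the vertex $v$, and put $p=p_v$. Then $B'_I=B_I(e)$ is a selfadjoint flow in $p\cM p$, with the normalized trace. Denote its algebras, bimodule and dimension by $\cM'$, $\cQ'$, $X'$ and $d'$. Its tail algebra lies in $p\cN_0p=\Cset p$. Since $r^*(e\otimes e)=p$, its moments are given by \eqref{eq:scalar}.

It remains to prove $d'=d$. Let $y\in\cM'$, and let $I_1<I_2<\cdots$ be intervals in $G$ accumulating at $1$. By Proposition \ref{prop:indep}(a), the Ces\`aro means of the $\iota_{I_k}(y)$ converge in $L^2$ to $E_\cQ(y)$. Lemma \ref{lem:tail}(b), applied to $B'$, shows that this limit lies in $\cQ'$. So $\cM'$ and $p\cQ p$ are independent over $\cQ'$. By \eqref{eq:induce} and Lemma \ref{lem:basis},
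\[
d'\le\dim(pXp)_{p\cQ p}\le\tau(p)^{-1}\dim(pX)_\cQ=d<2.
\]
Hence \eqref{eq:fourth} applies to $B'$. The fourth moment determines the dimension, so $d'=d$.

For $n=3$, formula \eqref{eq:scalar} is Wick's formula with crossing weight $\pm1$. The assertions for $n\ge5$ follow from Theorem \ref{thm:main}(b), (c) and Connes' theorem.
\end{proof}

\subsection{Concrete central limit laws}

For a flow as in Theorem \ref{thm:scalar}, the unit increments $x_k=B_{(k-1,k]}$ form a spreadable sequence with trivial tail. Each normalized sum $N^{-1/2}(x_1+\dots+x_N)$ has the law of $B_G$, which is therefore a central limit law in the sense of \cite[Section 9.2]{Ko}. Its moments are
\[
\tau(B_G^{2k})=\sum_\pi\int_{[0,1]^k}[\pi,t]\,dt.
\]

Let $q=A+A^{-1}$. A diagram of three chords with $j\le2$ crossings has no smoothing with a closed loop, so it contributes $q^j$. Three mutually crossing chords have exactly one smoothing with a loop. Since the chords are layered, its coefficient is $A$ or $A^{-1}$. Using $d-1=1-q^2$, we find
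\[
\tau(x_1x_2x_3x_1x_2x_3)=q^3+(1-q^2)A^{\pm1}.
\]
For $n\ge5$ this number is not real, which exhibits the failure of exchangeability. Reversing the order of the times interchanges $A$ and $A^{-1}$. Hence
\[
\tau(B_G^4)=2+q,\qquad\tau(B_G^6)=5+6q+3q^2+\tfrac12(q+q^3).
\]
The $q$-Gaussian law with the same fourth moment has sixth moment $5+6q+3q^2+q^3$. So for $n\ge5$ these laws are not $q$-Gaussian.

\subsection{Larger dimensions}

Section \ref{sec:braid} and Proposition \ref{prop:chaos} hold for every finite dimension, but we claim neither a classification nor injectivity for $d\ge2$. The proof above suggests a question. For an ergodic flow of finite dimension with injective tail algebra, is injectivity of $\cM$ equivalent to subexponential growth of the traces of the supports of the braided symmetrizers? It would also be interesting to find the laws in Theorem \ref{thm:scalar} in closed form.

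\end{document}
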